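# An effective Kazhdan–Margulis–Zassenhaus lemma for Hilbert geometries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Margulis constant of $n$-dimensional Hilbert geometries lies between $\exp(-C\sqrt{n\log n})$ and $C/n$. For strictly convex compact manifolds we obtain the polynomial lower bound $n^{-C}$. Both lower bounds improve the exponential ones known for hyperbolic space.

## Introduction

The thick–thin decomposition of a convex projective orbifold rests on a theorem of Crampon and Marquis [CM], found independently by Cooper, Long and Tillmann [CLT]. Let $\Omega\subset\mathbb P^n$ be a properly convex open set and $\Gamma$ a discrete subgroup of $\mathrm{Aut}(\Omega)$. Write $\Gamma_\varepsilon(x)$ for the group generated by the $\gamma\in\Gamma$ with $d_\Omega(x,\gamma x)\le\varepsilon$. The theorem provides $\varepsilon_n>0$ and $m_n$ such that $\Gamma_{\varepsilon_n}(x)$ always has a nilpotent subgroup of index at most $m_n$. These constants come from compactness arguments. Our aim is to estimate them.

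Throughout, $n\ge2$, and $C$ denotes an absolute constant which may change from line to line.

**Theorem 1.** *Put $\varepsilon_n=\exp(-C\sqrt{n\log n})$ and $m_n=n^{Cn}$. For every properly convex open set $\Omega\subset\mathbb P^n$, every discrete group $\Gamma\subset \mathrm{Aut}(\Omega)$ and every $x\in\Omega$, the group $\Gamma_{\varepsilon_n}(x)$ has a nilpotent subgroup of index at most $m_n$.*

*Conversely, any constants with this property satisfy $m_n\ge2^{n-1}(n-1)!$ and, for $n\geq4$, $\varepsilon_n<1/\lfloor n/4\rfloor$.*

A matrix is *proximal* if it has exactly one eigenvalue of maximal modulus, counted with multiplicity.

**Theorem 2.** *Suppose that $\Omega$ is strictly convex and that every element of infinite order of $\Gamma$ is proximal. Then one can take $\varepsilon_n=\exp(-C(\log n)^4)$. If $\Gamma$ is also torsion-free, one can take $\varepsilon_n=n^{-C}$.*

The proximality hypothesis holds when $\Omega$ is strictly convex and $\Omega/\Gamma$ is compact [Be]. It also holds for groups of hyperbolic isometries without parabolic elements.

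The main step concerns growth. For a finite symmetric set $S\ni1$ in a group, put $\omega(S)=\lim\frac1L\log|S^L|$.

**Theorem 3.** *If such a set $S\subset\mathrm{GL}_d(\mathbb C)$ generates a group which is not virtually solvable, then $\omega(S)\ge\exp(-C\sqrt{d\log d})$.*

We know of no earlier estimate of $\varepsilon_n$ for Hilbert geometries, and the general Margulis lemma of Breuillard, Green and Tao [BGT] is ineffective. For hyperbolic space, the bounds surveyed by Belolipetsky [Bel, §5] are $e^{-Cn^2}$ for orbifolds (Ballmann–Gromov–Schroeder) and an exponential bound for manifolds (Kellerhals [K]). That survey also contains Kapovich's upper bound $C/\sqrt n$, and suggests that a polynomial lower bound should exist. Theorem 2 confirms this for manifolds without cusps.

Uniform exponential growth of linear groups is due to Eskin, Mozes and Oh [EMO]. Breuillard [Br2] obtained a bound depending only on $d$ from his height gap theorem [Br1]. Chen, Hurtado and Lee [CHL] reproved the height gap using almost laws, for whose length they give a doubly exponential bound. They also record Breuillard's question whether the gap is polynomial in $1/d$.

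Several ideas below are borrowed. From [Br1, Br2] we take the use of the product formula, both to select a place and to control eigenspaces. Lemma 3.2 is a Vandermonde estimate in the manner of Dobrowolski and Mignotte. Producing elements of small support from elements whose order has many prime factors imitates Babai and Seress [BaS] on permutation groups, and Blichfeldt on finite linear groups.

We do not obtain a polynomial bound for all discrete groups. The only step that costs more than $\exp(C(\log n)^4)$ is the exclusion of Jordan blocks in Lemma 3.7.

Here is a geometric consequence: *a compact strictly convex projective $n$-manifold, for instance a closed hyperbolic one, has a point of injectivity radius at least $n^{-C}$.* Indeed, its group $\Gamma$ is torsion-free, word hyperbolic and non-elementary [Be]. Suppose every $x$ is moved less than $\varepsilon=n^{-C}$ by a nontrivial element. By Theorem 2, $\Gamma_\varepsilon(x)$ lies in a unique maximal cyclic subgroup. This subgroup is locally constant in $x$, hence normal, which is impossible.

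## 1. Hilbert geometry

Put $d=n+1$. Let $\mathcal C\subset\mathbb R^d$ be an open convex cone over $\Omega$, and write $u\le w$ when $w-u\in\overline{\mathcal C}$. We identify $\mathrm{Aut}(\Omega)$ with the group of matrices of determinant $\pm1$ preserving $\mathcal C$. For $x,y\in\mathcal C$, the Hilbert distance is
$$d_\Omega(x,y)=\tfrac12\log(b/a),$$
where $a$ is maximal and $b$ minimal such that $ax\le y\le bx$. Discrete subgroups act properly on $\Omega$.

**Lemma 1.1.** *For each $x\in\Omega$ there is a norm on $\mathbb R^d$ such that*
$$\|g^{\pm1}\|\le\|g\|\,\|g^{-1}\|\le e^{2d_\Omega(x,gx)}\qquad(g\in\mathrm{Aut}(\Omega)).$$
*If $\Gamma$ is discrete and $S=\{\gamma\in\Gamma: d_\Omega(x,\gamma x)\le\varepsilon\}$, then $\omega(S)\le4d^2\varepsilon$.*

*Proof.* Take $B=\{u:-x\le u\le x\}$ as unit ball. If $ax\le gx\le bx$, then $aB\subset gB\subset bB$. Also $\|g^{\pm1}\|\ge1$, since $|\det g|=1$. This gives the first assertion.

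Choose $c>0$ with $\|\gamma-1\|\ge c$ for all $\gamma\ne1$ in $\Gamma$. The set $S^L$ is $ce^{-2L\varepsilon}$-separated in the ball of radius $e^{2L\varepsilon}$ of $M_d(\mathbb R)$. Hence $|S^L|\le(1+2e^{4L\varepsilon}/c)^{d^2}$. ∎

*Proof of the converse part of Theorem 1.* The paraboloid $\{y>|z|^2\}$ is preserved by the maps
$$T_b(z,y)=(z+b,\ y+2\langle z,b\rangle+|b|^2).$$
Conjugating by dilations shows that the displacement of $(0,A)$ under $T_b$ tends to $0$ as $A\to\infty$.

For $z\in\mathbb R^{n-1}$, the semidirect product of $\mathbb Z^{n-1}$ with the signed permutations is therefore generated by elements of arbitrarily small displacement. An element of a nilpotent subgroup of finite index has linear part which is both unipotent and of finite order, hence trivial. This gives the bound on $m_n$.

Next let $k=\lfloor n/4\rfloor$ and $R=\mathbb Z[X]/(X^{2k}-X^k-1)$. Write $R\otimes\mathbb R=\prod E_i$ with $E_i=\mathbb R$ or $\mathbb C$. The components $\theta_i$ of the unit $X$ have modulus $\phi^{\pm1/k}$, where $\phi$ is the golden ratio.

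The product of the paraboloids $\{y_i>|z_i|^2\}\subset E_i\times\mathbb R$ has dimension at most $4k$. Multiply it by half-lines to obtain a properly convex $\Omega$ of dimension $n$. The maps $T_1$ and $(z_i,y_i)\mapsto(\theta_iz_i,|\theta_i|^2y_i)$ generate the discrete group $R\rtimes\mathbb Z$, which is not virtually nilpotent. At a point with $z_i=0$ and $y_i=A$ large, both have displacement at most $(2\log\phi)/k<1/k$. ∎

**Remark.** By Walsh [W], $\mathrm{Aut}(\Omega)$ has index at most $2$ in the full isometry group. So Theorem 1 holds for discrete groups of isometries, with constants $\varepsilon_n/3$ and $2m_n$.

## 2. The normalized height

From now on $d\ge2$, and **$X\lesssim Y$ means $X\le d^CY$**. We write $[a,b]=ab-ba$ and $(a,b)=aba^{-1}b^{-1}$.

Call $S\subset\mathrm{SL}_d(\mathbb C)$ *admissible* if it is finite, symmetric, contains $1$, and the Zariski closure $G$ of $\Gamma=\langle S\rangle$ is connected, almost simple and irreducible on $\mathbb C^d$.

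**Lemma 2.1.** *If $S\ni1$ is a symmetric generating set of a group $\Gamma$ and $\pi$ is a representation of dimension $N$, then $\pi(S^{N^2})$ and $\pi(\Gamma)$ have the same linear span.*

*Proof.* The spans of the $\pi(S^L)$ increase strictly until they become constant. ∎

So a linear function of $\pi(h)$ which is not identically zero on $\Gamma$ is nonzero somewhere on $S^{N^2}$.

Let $K$ be a number field, with absolute values extending the usual ones on $\mathbb Q$. We write
$$\int f_v=\sum_v\frac{[K_v:\mathbb Q_v]}{[K:\mathbb Q]}f_v,$$
and $\int_\infty$ for the archimedean part, which has total mass $1$. The product formula reads $\int\log|\alpha|_v=0$ for $\alpha\neq 0$. Put $\iota_v=1$ for archimedean $v$, and $\iota_v=0$ otherwise.

For a finite symmetric set $S\ni 1$ in $\mathrm{SL}_d(K)$, put
$$r_v(S)=\lim_{L\to\infty}\frac1L\log\max_{g\in S^L}\|g\|_v,\qquad \hat h(S)=\int r_v(S).$$
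This is Breuillard's normalized height. It satisfies $\hat h(S^L)=L\hat h(S)$ and does not depend on $K$. We enlarge $K$ freely.

**Theorem 2.2** (Breuillard [Br3]). *Let $\Lambda_v(\Sigma)$ be the largest absolute value at $v$ of an eigenvalue of an element of $\Sigma$. Then*
$$r_v(S)\le\max_{1\le k\le2d^3}\tfrac1k\log\Lambda_v(S^k)+\iota_v\log(2^8d^5).$$

The next lemma combines the Rota–Strang norm with the ellipsoid of inertia, which is also used in [CM].

**Lemma 2.3.** *For every place $v$ and every $r>r_v(S)$, there is a norm with $\|s\|\le e^{(d+1)r}$ for all $s\in S$. It can be taken Hermitian if $v$ is archimedean, and ultrametric otherwise.*

*Proof.* For the norm $\sup_L\max_{g\in S^L}e^{-Lr}\|gu\|_v$ we have $\|s\|\le e^r$. This suffices at finite places.

At an archimedean place, let $B\subset\mathbb C^d$ be the unit ball of this norm, and put $Q(\varphi)=\int_B|\varphi(u)|^2du$ for linear forms $\varphi$. Since $\det s=1$ and $sB\subset e^rB$, we have $Q(\varphi\circ s)\le e^{(2d+2)r}Q(\varphi)$. Take the norm dual to $\sqrt Q$. ∎

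## 3. Proofs of the theorems

### 3.1. Three technical lemmas

For a function $\varphi$ on the spectrum of $g$, put $\varphi(g)=\sum\varphi(\lambda)P_\lambda$, where $P_\lambda$ is the projector on the generalized eigenspace. We write $\|\cdot\|_2$ for the Hilbert–Schmidt norm.

**Lemma 3.1.** *Suppose $\|g^{\pm1}\|\le e^\ell$ for a Hermitian norm. In a suitable orthonormal basis write $g=D+N$, with $D$ diagonal and $N$ strictly upper triangular. Then $\|N\|\le2\sqrt d\sinh\ell$. If $|\varphi|\le1$, and $|\lambda-\mu|\ge\sigma$ whenever $\varphi(\lambda)\ne\varphi(\mu)$, then*
$$\|\varphi(g)-\varphi(D)\|\le(1+2\|N\|/\sigma)^{d^2}-1.$$

*Proof.* The singular value decomposition gives $\|g^*-g^{-1}\|\le2\sinh\ell$. Since $N^*$ is the strictly lower triangular part of $g^*-g^{-1}$, comparing Hilbert–Schmidt norms bounds $\|N\|$.

Next,
$$(z-g)^{-1}=\sum_{k=0}^{d-1}\big((z-D)^{-1}N\big)^k(z-D)^{-1}.\tag{1}$$
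For each value of $\varphi$, integrate (1) around the union of the discs of radius $\sigma/2$ centred at the corresponding eigenvalues. The contours have total length at most $\pi d\sigma$, and $\|(z-D)^{-1}\|\le2/\sigma$ on them. With $y=2\|N\|/\sigma$, this bounds the difference by $d\sum_{k=1}^{d-1}y^k\le(1+y)^{d^2}-1$. ∎

**Lemma 3.2.** *Let $k\ge2$, and let $\alpha\in K^\times$ satisfy $\alpha^j\ne1$ for $1\le j<k$. Put $\theta_v=(3k)^{-\iota_v}$. Then*
$$\int\log^+\frac{\theta_v}{|1-\alpha|_v}\le\frac{\log k}{k-1}+4k\int\log^+|\alpha|_v.$$

*Proof.* Let $V=\det(\alpha^{ij})_{0\le i,j<k}=\prod_{i<j}(\alpha^j-\alpha^i)\ne0$. At every place,
$$|V|_v\le k^{\iota_vk/2}\max(1,|\alpha|_v)^{k^3}.$$
If $|1-\alpha|_v<\theta_v$, each of the $\binom k2$ factors has absolute value at most $|1-\alpha|_v/\theta_v$. Apply the product formula to $V$. ∎

**Lemma 3.3.** *Let $\zeta\ne1$ be a root of unity whose order has no prime factor above $p$. For $0<a\le1/2$,*
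$$\int_\infty\log\big(1+a/|1-\zeta|_v\big)\le Cp\,a\log(1/a).$$

*Proof.* Let $m$ be the order. We have $|1-e^{2\pi ij/m}|\ge4j/m$ for $1\le j\le m/2$. So the sum of the integrand over all nontrivial $m$-th roots of unity is at most $2m\int_0^1\log(1+a/(4t))\,dt$. Divide by $\varphi(m)\ge m/p$. ∎

### 3.2. From growth to height

**Proposition 3.4.** *If $S$ is admissible and $\omega(S)\le d^{-C}$, then $S$ is conjugate into $\mathrm{SL}_d(\overline{\mathbb Q})$ and $\hat h(S)\lesssim\omega(S)$.*

*Proof.* The definition of $\hat h$ also makes sense over a function field of one variable, with its product formula. We prove the following claim.

> If $K\subset\mathbb C$ is a number field or such a function field, $S\subset\mathrm{SL}_d(K)$ is admissible, and $\hat h(S)\ge1$, then $\omega(S)\gtrsim1$.

The claim implies the proposition. Suppose some trace of $\Gamma$ is transcendental. View the field generated by the entries of $S$ as a function field of one variable in which this trace has a pole. Then $\hat h(S)>0$, and we may rescale the weights of the places so that $\hat h(S)=1$. This contradicts the smallness of $\omega(S)$.

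So all traces are algebraic, and by irreducibility $\Gamma$ is conjugate into $\mathrm{SL}_d(\overline{\mathbb Q})$. The claim gives $\hat h(S)<1$. If $\hat h(S)>0$, apply it to $S^m$ with $m=\lceil1/\hat h(S)\rceil$.

*Step 1: an identity.* Choose a basis $b_i\in S^{d^2}$ of $M_d(K)$, with dual basis $b^i$ for the trace form. Choose at most $d^4$ elements $c_j\in S^{d^4}$ whose conjugation operators span those of $G$. For $Y\in M_d$ put
$$\Phi_0(Y)=Y^2-Y,\qquad\Phi_j(Y)=[Y,c_j^{-1}Yc_j].$$
Let $I$ be the linear span of the products of an affine function of $Y$ with a coordinate of some $\Phi_j$, $j\geq0$.

For $X\in\mathrm{Lie}(G)$, the operator $\mathrm{ad}X$ is a linear combination of the conjugations by the $c_j$. So the coordinates of
$$[Y,[Y,[Y,X]]]=Y^3X-3Y^2XY+3YXY^2-XY^3$$
lie in $I$. Using $\Phi_0$, so do those of $[Y,X]$. By Schur's lemma, these linear forms span all the forms vanishing on scalars. Hence:
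$$\text{the coordinates of }Y-\tfrac1d\mathrm{tr}(Y)\,1\text{ lie in }I.\tag{2}$$
Expressing (2) amounts to solving a linear system over $K$ of size $\lesssim1$.

*Step 2: a place.* Define the height of a finite family $\mathcal F\subset K$ as $\int\log^+\max_{a\in\mathcal F}|a|_v$. The traces of $S^L$ form a family of height at most $L\hat h(S)+\log d$. By Cramer's rule, the following numbers together form a family $\mathcal F$ of height $\lesssim\hat h(S)$:

- the coordinates of the $b^i$ in the basis $(b_i)$;
- the traces and coordinates of the elements of $S^{3d^4}$;
- the coefficients of a solution of (2).

There is therefore a place $v$ with $r_v(S)>0$ and
$$\kappa:=\iota_v+\log^+\max_{a\in\mathcal F}|a|_v\lesssim r_v(S).$$
Note that $r_v(S)>0$ forces $\kappa>0$. Extend $|\cdot|_v$ to $\overline K$, and give $M_d(\overline K)$ the sup norm in the basis $(b_i)$. Let $M$ stand for any factor of the form $\exp(d^C\kappa)$. Then
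$$\|YZ\|\le M\|Y\|\|Z\|,\qquad\|Y\|\le M\max_i|\mathrm{tr}(Yb_i)|,$$
and the eigenvalues of $Y$ are bounded by $M\|Y\|$.

*Step 3: an expanding element.* Some element of $S^L$ has norm at least $e^{Lr_v(S)}/M$. Hence some $g\in\Gamma$ of word length $\lesssim1$ has an eigenvalue of modulus at least $e^{d\kappa}$. Since $\det g=1$, its eigenvalues split into two nonempty sets, of moduli $\ge\rho$ and $\le\rho e^{-\kappa}$ for some $\rho$.

Let $P$ be the spectral projector of the first set. The eigenvalues of $g^{\pm1}$ are bounded by $M$. The Bézout relation between the two factors of the characteristic polynomial gives $\|P\|\le M$.

If $\prod_{i=1}^k(g-\lambda_i)Z=0$, Newton interpolation gives
$$g^aZ=\sum_{j<k}h_{a-j}(\lambda_1,\dots,\lambda_{j+1})\prod_{i\le j}(g-\lambda_i)Z,$$
where $h_m$ is the complete symmetric polynomial. Apply this to $g$ on the image of $1-P$, and to $g^{-1}$ on the image of $P$. For
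$$\psi(Y)=\log\frac{\|PY\|}{\|(1-P)Y\|}\qquad(Y\in\Gamma)$$
and $a\ge0$, we obtain
$$\psi(g^aY)\ge\psi(Y)+a\kappa-2d\,\iota_v\log(a+1)-\log M.$$
Let $B=\{Y\in\Gamma:|\psi(Y)|\le T\kappa\}$, where $T\lesssim1$ will be chosen in Step 5. There is $a_0\lesssim1$ such that the sets $g^{ia_0}B$, $i\ge0$, are pairwise disjoint.

*Step 4: an almost invariant measure.* Suppose $\omega(S)<\delta\le1$. Choose $L$ with $|S^{L+1}|\le e^\delta|S^L|$, and let $\nu$ be the uniform probability on $S^L$. Left translation by an element of $S$ changes the measure of any set by at most $2\delta$.

Consider $4d^7$ of the disjoint translates of $B$. If $\delta=d^{-C}$ is small enough, they show that $\nu(\gamma^{-1}B)\le1/(2d^7)$ for each $\gamma$ among the $b_i$ and the $c_jb_i$. There are at most $d^7$ such $\gamma$. So there is $f\in\Gamma$ such that no $b_if$ and no $c_jb_if$ lies in $B$.

*Step 5: contradiction.* If $Y\in\Gamma\setminus B$, then $\|(P-\theta)Y\|\le Me^{-T\kappa}\|Y\|$ for some $\theta\in\{0,1\}$. Applying this to $b_if$ and $c_jb_if$ gives
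$$\|\Phi_j(P)b_if\|\le Me^{-T\kappa}\|f\|.$$
The identity $\sum_ib_iYb^i=\mathrm{tr}(Y)1$ yields
$$\mathrm{tr}(fb_k)\,\Phi_j(P)=\sum_i\Phi_j(P)\,b_if\,b_kb^i.$$
Choosing $k$ with $|\mathrm{tr}(fb_k)|\ge\|f\|/M$, we get $\|\Phi_j(P)\|\le Me^{-T\kappa}$.

Since $\Phi_0(P)=0$, (2) shows that the eigenvalues of $P-\frac1d\mathrm{tr}(P)1$ have modulus at most $Me^{-T\kappa}$, with $M$ independent of $T$. But two of them differ by $1$. This is impossible for $T=d^C$ large enough. ∎

### 3.3. Key lemmas on sets of small height

In this subsection $S\subset\mathrm{SL}_d(\overline{\mathbb Q})$ is admissible and $\Gamma=\langle S\rangle$.

**Lemma 3.5.** *If $\hat h(S)\le d^{-C}$, the eigenvalues of every $g\in S$ are roots of unity, and the prime factors of their orders are $\lesssim1$.*

*Proof.* Let $\hat h(S)\le\eta$ with $\eta>0$. Lemma 2.3 provides norms with $\|s\|_v\le e^{\ell_v}$ on $S$ and $\int\ell_v\lesssim\eta$. At almost all places we keep the standard norm, with $\ell_v=0$.

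Fix $k\ge2$, and join two eigenvalues of $g$ when their ratio has order less than $k$. Suppose this graph is disconnected, and let $P$ be the spectral projector of one component.

The function $h\mapsto\mathrm{tr}([P,h^{-1}Ph]^2)$ is not identically zero on $G$. Indeed, $P$ is a sum of projectors on weight spaces of a maximal torus. It is therefore orthogonal for a Hermitian form invariant under a suitable compact form $U$ of $G$. On $U$ the function equals $-\|[P,h^{-1}Ph]\|_2^2$. If it vanished, the $U$-conjugates of $P$ would generate a commutative algebra. The connected group $U$ would fix its finitely many idempotents, contradicting irreducibility.

By Lemma 2.1, there is $h\in S^{d^8}$ such that $[P,h^{-1}Ph]$ has an eigenvalue $\beta\ne0$. Put
$$u_v=\sum\log^+\frac{\theta_v}{|1-\lambda/\mu|_v},$$
summing over $\lambda$ in the component and $\mu$ outside it. Lemma 3.2 gives $\int u_v\lesssim(\log k)/k+k\eta$. For these pairs, $|\lambda-\mu|_v\ge\theta_ve^{-\ell_v-u_v}$.

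At a finite place, the Bézout relation gives $\log\|P\|_v\lesssim\ell_v+u_v$. At an archimedean place, Lemma 3.1 applied to $R=2P-1$ gives
$$\log\|R\|_v\le d^2\log\big(1+6k\sqrt d\,(e^{2\ell_v}-1)e^{u_v}\big)\lesssim k\ell_v+u_v.$$
Since $[P,h^{-1}Ph]=\frac14[R,h^{-1}Rh]$, at every place we have
$$\log|\beta|_v\le-\iota_v\log2+d^C(k\ell_v+u_v).$$
The product formula gives $\log2\lesssim(\log k)/k+k\eta$. This fails if we take first $k$, and then $1/\eta$, to be large fixed powers of $d$.

So the graph is connected. All ratios of eigenvalues are then products of roots of unity of order less than $k$. We conclude using $\det g=1$. ∎

**Lemma 3.6.** *Suppose $\hat h(S)\le\eta\le d^{-C}$, with $\eta>0$.*

1. *At each finite place, $\Gamma$ preserves a lattice. There is $\ell\lesssim\eta$ such that each archimedean place has a Hermitian norm with $\|s\|\le e^\ell$ on $S$.*
2. *If $g\in S$ has finite order, then $\hat h(S\cup\langle g\rangle)\lesssim\eta\log(1/\eta)$.*

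*Proof.* (1) Lemma 3.5 applies to $S^{2d^3L}$ for some integer $L\gtrsim1/\eta$. Theorem 2.2 for $S^L$ then gives $Lr_v(S)\le\iota_v\log(2^8d^5)$. At archimedean places, use Lemma 2.3. At finite places all traces are integral. Since $\Gamma$ spans $M_d$, it is bounded, and so preserves a lattice.

(2) Every power of $g$ has the form $\varphi(g)$ with $|\varphi|=1$. By Lemma 3.1, at an archimedean place and for all integers $j$,
$$\log\|g^j\|_v\le d^2\sum_{\lambda\ne\mu}\log\Big(1+\frac{4\sqrt d\sinh\ell}{|\lambda-\mu|_v}\Big).$$
Integrate using Lemmas 3.3 and 3.5. The finite places contribute nothing. ∎

**Lemma 3.7.** *If $\hat h(S)\le\exp(-C\sqrt{d\log d})$, every $g\in S$ has finite order.*

*Proof.* Let $\eta$ be the stated bound. Take $\ell>0$ as in Lemma 3.6, and put $a=2\sqrt d\sinh\ell\lesssim\eta$. Suppose the largest Jordan block of $g$ has size $j\ge2$, with eigenvalue $\lambda$. Then
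$$W=(g-\lambda)^{j-1}P_\lambda=(g-\lambda)^{j-1}\prod_{\mu\ne\lambda}\Big(\frac{g-\mu}{\lambda-\mu}\Big)^j\ne0,$$
where the product is over distinct eigenvalues. Choose $h\in S^{d^2}$ with $\beta=\mathrm{tr}(Wh)\ne0$.

At an archimedean place, let $\sigma_v=\min_{\mu\ne\lambda}|\lambda-\mu|_v$, with $\sigma_v=\infty$ if $\lambda$ is the only eigenvalue. Integrate $(z-\lambda)^{j-1}$ times (1) on the circle of centre $\lambda$ and radius $\min(da,\sigma_v/2)$. This gives
$$\|W\|_v\le3(da)^{j-1}(1+2a/\sigma_v)^d.$$
By Lemma 3.3, $\int_\infty\log|\beta|_v\le(j-1)\log(da)+C\log d$.

If $\mu/\lambda$ has order $m$, the finite places contribute $\Lambda(m)/\varphi(m)$ to $\int-\log|\lambda-\mu|_v$, where $\Lambda$ is von Mangoldt's function. There are at most $\varphi(m)$ such $\mu$. Splitting at $y=3\sqrt{d\log d}$, the finite places contribute to $\int\log|\beta|_v$ at most
$$j\Big(\sum_{m\le y}\Lambda(m)+\frac{2d\log y}y\Big)\le Cj\sqrt{d\log d}.$$
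The product formula gives $\log(1/(da))\le C\sqrt{d\log d}$, which is false if the constant in the statement is large enough. So $g$ is semisimple, and Lemma 3.5 concludes. ∎

**Lemma 3.8.** *Let $t\in\Gamma$ be non-scalar and of finite order, and let $y\ge3$. There are $h_1,h_2\in\Gamma$ of word length at most $d^{Cy^2}$ such that the order of $g=(t,h_1)(t,h_2)$ is either infinite or divisible by every odd prime $q\le y$.*

*Proof.* For each such $q$, choose $\tau_q\in\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ which raises the roots of unity of order prime to $q$ to the power $q$. If $g$ has finite order prime to $q$, then
$$f_q(h_1,h_2):=\mathrm{tr}(g^q)-\mathrm{tr}(\tau_qg)=0.$$
The product $\prod_qf_q$ is a linear function of a representation of $\Gamma\times\Gamma$ of dimension at most $\prod_q2d^{4q}$. By Lemma 2.1, it suffices to show that this product is not identically zero.

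Embed $\Gamma$ in $G\times\prod_q\tau_qG$, and let $H$ be its Zariski closure. Each $f_q$ extends to a regular function on $H\times H$. Since $H^0\times H^0$ is irreducible, it suffices to show that no single $f_q$ vanishes on it.

The Lie algebra of $H$ surjects onto each simple factor, so it is semisimple. The ideal complementary to the kernel of the first projection is isomorphic to $\mathrm{Lie}(G)$, equivariantly for $t$. Choose a maximal torus of $G$ containing $t$ and a root $\alpha$ with $\alpha(t)\ne1$. Lift root vectors $e_{\pm}$ for $\pm\alpha$ to that ideal. They define a homomorphism $\mathrm{SL}_2(\mathbb C)\to H^0$, and
$$(t,\exp ue_\pm)=\exp\big((\alpha(t)^{\pm1}-1)ue_\pm\big).$$
So $g$ can be the image of a matrix of $\mathrm{SL}_2(\mathbb C)$ with any prescribed trace.

If $f_q$ vanished, the weights of $\mathrm{SL}_2$ in the $\tau_q$-component would be $q$ times its weights in the first component. The highest would be some $qw\ge3$. But then $qw-2$ would also be a weight, and it is not a multiple of $q$. ∎

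Fix $y=C(\log d)^{3/2}$, with $C$ so large that the set $\mathcal Q$ of odd primes $q\le y$ not dividing $d$ satisfies
$$|\mathcal Q|\ge10^4(1+\log d)\log y.\tag{3}$$
This is possible by Chebyshev's estimate. Let $E\ge d^8$ be an integer bounding the word lengths in Lemma 3.8, with $\log E\le C(\log d)^4$. Define the *support* of a matrix by
$$s(t)=\min_{\lambda}\mathrm{rank}(t-\lambda).$$

**Lemma 3.9.** *There is an absolute constant $C_0$ with the following property. Let $\eta_1\le d^{-C_0}$ be such that every admissible subset of $\Gamma$ of height at most $\eta_1$ consists of elements of finite order. Let $T$ be admissible, with $S^E\subset T\subset\Gamma$ and*
$$\hat h(T)\le\eta\le 1/e,\qquad\eta':=d^{C_0}\eta\log(1/\eta)\le\eta_1.$$
*Then for every non-scalar $t\in T$ there are an admissible $T'$, with $T\subset T'\subset\Gamma$ and $\hat h(T')\le\eta'$, and a non-scalar $t'\in T'$ with $s(t')\le s(t)/2$.*

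*Proof.* Lemma 3.8 gives $g\in T^8$, necessarily of finite order, whose order is divisible by every $q\in\mathcal Q$. Since $\mathrm{rank}[t,h]\le2s(t)$ for all $h$, we have $\mathrm{rank}(g-1)\le4s(t)$. Put $T'=(T^8\cup\langle g\rangle)^8$. Lemma 3.6 gives $\hat h(T')\le\eta'$.

*Choice of a prime.* For $q\in\mathcal Q$, group the eigenvalues of $g$ into classes with the same prime-to-$q$ part. In each class, mark one eigenvalue of largest multiplicity. Let $b_q$ be the total multiplicity of the unmarked eigenvalues.

Let $X$ be a random eigenvalue, chosen according to multiplicity, with primary components $X_p$. The entropy of a distribution is at least one minus its largest probability. Thus $b_q/d\le H(X_q\mid X_p,\ p\ne q)$. By the chain rule, as in Han's inequality,
$$\sum_{q\in\mathcal Q}b_q\le d\,H(X)\le(1+\log d)\,\mathrm{rank}(g-1).$$
For the last step, the eigenvalue $1$, of multiplicity $m_1$, contributes $m_1\log(d/m_1)\le d-m_1$. By (3), we can fix $q$ such that $b=b_q$ satisfies
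$$b\log q\le4\cdot10^{-4}s(t).\tag{4}$$

*Choice of $t'$.* Let $t_1\in\langle g\rangle$ have order $q$. It is non-scalar because $q\nmid d$. The commutator $(t_1,h^{-1}t_1h)$ is not scalar for all $h\in G$. Otherwise it would always equal $1$ by connectedness, and $G$ would have a non-central abelian normal subgroup.

By Lemma 2.1, there is $h\in S^{d^8}$ such that $t_2=h^{-1}t_1h$ gives a non-scalar $t'=(t_1,t_2)\in T'$.

*Finite places.* For sets $B_1,B_2$ of $q$-th roots of unity, put $P_i=1_{B_i}(t_i)$ and $Z=[P_1,P_2]$. Let $m$ be the number of nonzero eigenvalues of $Z$, with multiplicity. Their product $\beta\neq0$ is the sum of the principal $m\times m$ minors of $Z$.

Work in a basis of a $\Gamma$-invariant lattice. Fourier inversion on $\langle t_i\rangle$ shows that $qP_i$ is integral. So $\beta$ is integral at the finite places not dividing $q$.

At $v\mid q$, the projectors on the classes above are integral, being spectral projectors of a power of $g$ of order prime to $q$. Each $P_i$ therefore differs from an integral matrix by a matrix of rank at most $b$. Hence $Z$ is an integral matrix plus a matrix of rank at most $4b$ with entries in $q^{-2}\mathcal O_v$. Expanding minors by columns gives $|\beta|_v\le|q|_v^{-8b}$.

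*Archimedean places.* Use the norms of Lemma 3.6 for $T'$. Below, $o$ denotes an error $\lesssim\eta_1$, which is as small as we wish when $C_0$ is large.

The eigenvalues of $t_i$ are $4/q$-separated, and $q\lesssim1$. Lemma 3.1 gives unitary matrices $D_i$ with $t_i=D_i+o$ and $P_i=1_{B_i}(D_i)+o$. The matrix $Z_0=[1_{B_1}(D_1),1_{B_2}(D_2)]$ is skew-Hermitian of norm at most $1/2$. Hence $\|Z\|\le2/3$.

The product formula for $\beta$ now gives $m\log(3/2)\le8b\log q$. Consequently
$$\|Z_0\|_2^2\le|\mathrm{tr}Z^2|+o\le\tfrac49m+o\le9b\log q+o.$$

A uniformly random set $B$ separates two given eigenvalues with probability $1/2$. So for every matrix $A$,
$$\|[D_i,A]\|_2^2\le8\,\mathbb E_B\|[1_B(D_i),A]\|_2^2.$$
Using this twice, at every archimedean place we obtain
$$\|t'-1\|_2^2\le\|[D_1,D_2]\|_2^2+o\le576\,b\log q+\tfrac12.$$

*Conclusion.* The element $t'$ has finite order. Each of its eigenvalues $\lambda\ne1$ satisfies $\int_\infty|\lambda-1|_v^2\ge1$, since $\lambda-1$ is a nonzero algebraic integer. Also $\sum_\lambda|\lambda-1|^2\le\|t'-1\|_2^2$. Thus
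$$1\le s(t')\le\mathrm{rank}(t'-1)\le576\,b\log q+\tfrac12.$$
With (4), this gives $s(t')\le1152\,b\log q\le s(t)/2$. ∎

**Proposition 3.10.** *Let $S\subset\mathrm{SL}_d(\overline{\mathbb Q})$ be admissible.*

1. *We have $\hat h(S)\ge\exp(-C\sqrt{d\log d})$.*
2. *If every element of $\Gamma$ whose eigenvalues are roots of unity has finite order, then $\hat h(S)\ge\exp(-C(\log d)^4)$.*
3. *If every such element is scalar, then $\hat h(S)\ge d^{-C}$.*

*Proof.* Assertion (3) follows from Lemma 3.5. The hypothesis on $\eta_1$ in Lemma 3.9 holds with $\eta_1=\exp(-C\sqrt{d\log d})$, by Lemma 3.7. In case (2) it holds with $\eta_1=d^{-C}$, by Lemma 3.5.

Put $\eta_0=\eta_1\exp(-C_1(\log d)^2)$, with $C_1$ large, and suppose $E\hat h(S)\le\eta_0$. Start from $T=S^E$ and any non-scalar $t\in S$. Each application of Lemma 3.9 multiplies the height bound by at most $d^{C_0}\log(1/\eta_0)$. So the lemma can be applied $\lfloor\log_2d\rfloor+1$ times. This produces a non-scalar element of support less than $1$, which is absurd. Hence $\hat h(S)>\eta_0/E$, which proves (1) and (2). ∎

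### 3.4. Solvable and nilpotent groups

We return to $d=n+1$. Recall Schreier's lemma: a subgroup of index $m$ in $\langle S\rangle$ is generated by its intersection with $S^{2m}$.

**Lemma 3.11.** *If $\varepsilon\le d^{-C}$ and $\Delta=\Gamma_\varepsilon(x)$ is virtually solvable, then $\Delta$ is virtually nilpotent.*

*Proof.* Let $H$ be the Zariski closure of $\Delta$, and put $\Delta^0=\Delta\cap H^0$. The unipotent elements of $\Delta^0$ form a discrete group $U$, normal in $\Delta$ and containing the commutator subgroup of $\Delta^0$.

The group $U$ is a lattice in its real Zariski closure, and $\log U$ spans a lattice in the Lie algebra $\mathfrak u$ of that closure [R, Ch. II]. So $\Delta$ acts on $\mathfrak u$ by integer matrices of size $m\le d^2$.

The solvable group $H^0$ acts triangularly on $\mathfrak u_{\mathbb C}$. If all its diagonal characters are trivial, then $H^0$ is nilpotent and we are done. Otherwise one of them, $\chi$, has infinite image on $\Delta^0$.

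The stabilizer of $\chi$ in $\Delta$ has index at most $m$. It acts on the $\chi$-isotypic part of the semisimplification of $\mathfrak u_{\mathbb C}$, and the determinant of this action has infinite image. So some $\gamma$ of word length at most $2m$ has an eigenvalue on $\mathfrak u_{\mathbb C}$ which is not a root of unity.

By Blanksby and Montgomery [BM], a nonzero algebraic integer of degree at most $m$ which is not a root of unity has a conjugate of modulus at least $1+(30m^2\log6m)^{-1}$. Lemma 1.1 bounds all these conjugates by $e^{4m\varepsilon}$. This is a contradiction. ∎

**Lemma 3.12.** *A finitely generated, virtually nilpotent, discrete subgroup $\Delta$ of $\mathrm{Aut}(\Omega)$ has a nilpotent subgroup of index at most $n^{Cn}$.*

*Proof.* Choose a torsion-free nilpotent normal subgroup $\Delta_0$ of finite index, with connected Zariski closure $H^0$. It acts freely and properly on $\Omega\cong\mathbb R^n$, so its Hirsch length is at most $n$.

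The group $\Delta$ acts on $\Delta_0^{\rm ab}\otimes\mathbb Q$ through a finite group. By Minkowski's bound, the kernel $\Delta_1$ has index at most $(2n)!$. For $\gamma\in\Delta_1$, the homomorphism $h\mapsto(\gamma,h)$ from $H^0$ to $(H^0)^{\rm ab}$ has finite image on $\Delta_0$. It is therefore trivial.

The Zariski closure of $\Delta_1$ has the form $FH^0$ for a finite group $F$ [BoS, Lemme 5.11]. An automorphism of finite order of a nilpotent Lie algebra is trivial if it is trivial on the abelianization. Hence $F$ centralizes $H^0$.

By Jordan's theorem, $F$ has an abelian subgroup $A$ of index at most $J(d)$, and one can take $J(d)=(d+1)!$ for $d\ge71$ [Co]. The group $\Delta_1\cap AH^0$ is nilpotent, of index at most $(2n)!\,J(d)$ in $\Delta$. ∎

### 3.5. Proof of Theorems 1, 2 and 3

*Proof of Theorem 3.* Let $H$ be the Zariski closure of $\langle S\rangle$. Choose a simple ideal $\mathfrak g$ of the quotient of $\mathrm{Lie}(H)$ by its radical. By Levi's theorem, $\mathfrak g$ has a nontrivial irreducible representation $V$ of dimension at most $d$. Let $G\subset\mathrm{SL}(V)$ be the corresponding connected group.

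There are at most $d$ simple ideals, and $|\mathrm{Out}(\mathfrak g)|\le6$. So the elements of $\langle S\rangle$ which preserve $\mathfrak g$ and act on it by inner automorphisms form a subgroup of index at most $6d$. Take its intersection with $S^{12d}$, map it to $\mathrm{Inn}(\mathfrak g)$, and let $S'$ be the full preimage in $G$.

Then $S'$ is admissible and $\omega(S')\le12d\,\omega(S)$. Propositions 3.4 and 3.10(1) conclude. ∎

*Proof of Theorem 1.* By Lemma 1.1 and Theorem 3, the group $\Gamma_{\varepsilon_n}(x)$ is virtually solvable. Apply Lemmas 3.11 and 3.12. The converse part was proved in Section 1. ∎

*Proof of Theorem 2.* By Lemmas 3.11 and 3.12, it suffices to bound $\varepsilon$ from below when $\Delta=\Gamma_\varepsilon(x)$ is not virtually solvable. Let $H$ be its Zariski closure and $\Delta^0=\Delta\cap H^0$. We show that $V$ can be chosen in the proof of Theorem 3 so that elements of infinite order remain proximal.

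By Schur's theorem, $\Delta$ has elements of infinite order. For such an element $g$, the normalized powers of $g$ converge to a projector $u\mapsto\varphi_g(u)\xi_g$, with $\xi_g\in\overline{\mathcal C}$ and $\varphi_g>0$ on $\mathcal C$. By strict convexity, $\ker\varphi_g$ meets $\overline\Omega$ only at $[\xi_{g^{-1}}]$.

The group $\Delta^0$ fixes no $[\xi_g]$. Suppose it does, and put $z=\xi_g+\xi_{g^{-1}}\in\mathcal C$. Each $\gamma\in\Delta^0$ has bounded displacement on the ray $[z+a\xi_g]$, $a\ge0$, which contains the points $g^k[z]$ for $k\ge0$. By properness, the conjugates $g^{-k}\gamma g^k$ take finitely many values. So $\gamma$ commutes with a power of $g$, and fixes $[\xi_{g^{-1}}]$ too. Then $\Delta^0$ acts properly by translations on the axis of $g$. It is thus virtually cyclic, a contradiction.

Let $W$ be the span of the $\xi_g$, and let $W'=W\cap\bigcap_g\ker\varphi_g$. A $\Delta^0$-invariant subspace of $W$ not contained in $W'$ contains some $\xi_g$. By the previous paragraph, it contains two non-proportional ones. No $\varphi_{g'}$ vanishes on both, so the subspace contains every $\xi_{g'}$.

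Thus $V_0=W/W'$ is irreducible under $\Delta^0$. Neither $\xi_g$ nor $\xi_{g^{-1}}$ lies in $W'$. So $\dim V_0\ge2$, and every element of infinite order is proximal on $V_0$. In particular $V_0$ is absolutely irreducible.

Up to scalars, $V_0\otimes\mathbb C$ is a tensor product of irreducible representations of simple factors of $H^0$. Take $V$ to be one of them. A tensor product of matrices is proximal only if each factor is. Hence every element of $\langle S'\rangle$ is proximal or of finite order. If $\Gamma$ is torsion-free, every element of $\langle S'\rangle$ is proximal or scalar.

Lemma 1.1, Proposition 3.4 and parts (2) and (3) of Proposition 3.10 now give the two bounds. ∎
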